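# Scattering by a smooth convex obstacle can be computed at a cost independent of the frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider plane-wave scattering by a smooth obstacle with positive curvature. The obstacle may be sound-soft or sound-hard, in any dimension, or a perfect conductor in three dimensions. We give a fully discrete Galerkin method that computes the boundary data with uniform error $\varepsilon$ in $O(\varepsilon^{-\delta})$ operations, for every $\delta>0$. For analytic or Gevrey boundaries it needs $O(\log^C(1/\varepsilon))$ operations. The constants are independent of the wavenumber, and the count includes quadrature and linear algebra. The method rests on a coercive formulation with no oscillatory integrals and on a new regularity theorem, which we prove by energy estimates.

## 1. Introduction

### 1.1 The problem

Let $\mathcal O\subset\mathbb R^d$, $d\ge2$, be a bounded convex domain with $C^\infty$ boundary $\Gamma$ and outward normal $\nu$. Assume that the eigenvalues $\kappa_j$ of $S=d\nu$ satisfy $\kappa_j\ge\kappa_0>0$.

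The total field is $u=ge^{ik\alpha\cdot x}+u^s$, with $|\alpha|=|g|=1$. Each component of $u^s$ is an outgoing solution of $(\Delta+k^2)u^s=0$ outside $\mathcal O$, and
$$(I-\Pi)u=0,\qquad \Pi(\partial_\nu u+bu)=0\qquad\text{on }\Gamma. \tag{1}$$
We treat three cases together.

* **Sound-soft:** $g=1$, $\Pi=0$, $b=0$.
* **Sound-hard:** $g=1$, $\Pi=1$, $b=0$.
* **Perfect conductor:** $d=3$, $u$ is the electric field solving Maxwell's equations, $g\cdot\alpha=0$, $\Pi=\nu\nu^T$ and $b=\operatorname{tr}S$. Here (1) follows from $\nu\times u=0$ and $\operatorname{div}u=0$.

By the classical theory [4] and elliptic regularity, the solution exists, is unique, and is smooth up to $\Gamma$.

### 1.2 Previous results

Bruno, Geuzaine, Monro and Reitich [2] set the goal of "prescribed error tolerances within fixed computational times" at arbitrarily high frequency. They gave an algorithm and numerical evidence, without a convergence proof. The resulting field is surveyed in [3]. For smooth obstacles, the best rigorous results I know are two-dimensional and rest on the Melrose–Taylor expansion [18].

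* **Sound-soft obstacles.** Domínguez, Graham and Smyshlyaev [5] needed slightly more than $k^{1/9}$ unknowns; quadrature for their method is studied in [15]. Ecevit–Özen [8] and Ecevit–Eruslu [7] reduced this to $O(k^\delta)$. Ecevit [6] obtained a bounded number of unknowns by building in the leading Melrose–Taylor term. Stability comes from coercive integral equations such as that of [20]. The results [6–8] count unknowns and take the oscillatory Galerkin integrals as exact.
* **Sound-hard obstacles.** Anand, Boubendir, Ecevit and Lazergui [1] obtained $O(k^\delta)$ unknowns, *assuming* a coercive direct integral equation, which they note is not known. Their frequency-independent version also assumes knowledge of asymptotic terms that they note are not available.

In three dimensions there is the algorithm of Ganesh and Hawkins [9], but I know of no frequency-uniform convergence proof, either for acoustic or for electromagnetic waves. Exponential convergence with polylogarithmic growth in $k$ is known for convex polygons [13], but not, to my knowledge, for general analytic convex obstacles.

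### 1.3 New results

Put $\Lambda=(1+k^{2/3}(\alpha\cdot\nu)^2)^{1/2}\ge1$.

**Theorem 1.** *There are $k_0,p_0$, depending only on $\Gamma$, with the following property. For all $k\ge k_0$, all $\alpha,g$ and all integers $p\ge p_0$, the method of §6 is a uniquely solvable linear system with $O(p^{d+1})$ unknowns. It is assembled and solved in $O(p^{3d+3})$ operations. It gives approximations $u_p,u_p'$ to $u|_\Gamma,\partial_\nu u$ with*
$$\Lambda|u-u_p|+k^{-1}\Lambda|\nabla_\Gamma(u-u_p)|+k^{-2/3}|\partial_\nu u-u'_p|\le\varepsilon_p\quad\text{on }\Gamma. \tag{2}$$

*(a) For every $n$, $\varepsilon_p\le C_np^{-n}$.*

*(b) If $\Gamma$ is Gevrey of order $\sigma\ge1$, in particular if it is analytic, then $\varepsilon_p\le C\exp(-cp^\gamma)$ with $\gamma=\gamma(d,\sigma)>0$.*

*All constants are independent of $k,\alpha,g$. Thus error $\varepsilon$ costs $O(\varepsilon^{-\delta})$ operations for every $\delta>0$, and $O(\log^{(3d+3)/\gamma}(1/\varepsilon))$ operations in case (b), uniformly in $k\ge k_0$.*

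An operation is an exact arithmetic operation, a comparison, or the evaluation of an elementary function or of a derivative of order at most four of the support function of $\mathcal O$. Gauss rules are taken as tabulated.

The point is the joint bound in $k$ and $\varepsilon$. Switching from a conventional solver to leading-order asymptotics at large $k$ would cost a fixed power of $1/\varepsilon$.

Estimate (2) controls the electromagnetic surface current $(ik)^{-1}\nu\times\operatorname{curl}u$ uniformly. It also controls the exterior field. By [11], the single- and double-layer potentials map $L^2(\Gamma)$ to $L^2$ of any bounded exterior region with norms $O(k^{-3/4})$ and $O(1)$. So inserting $u_p,u'_p$ in Green's formula gives $u$ there with $L^2$ error $O(\varepsilon_p)$.

Theorem 1 follows from two results of independent interest.

* **Theorem 2** is a coercive formulation of all three problems, whose solution directly gives the physical boundary data.
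* **Theorem 3** bounds all derivatives of the envelope uniformly in $k$, with control of the growth in the order. For example, for an analytic sound-hard curve it gives the arclength derivative bounds
$$|\partial^n(e^{-ik\alpha\cdot x}u)|\le C^{n+1}(n+1)^{n/\gamma}\,(k^{-1/3}+|\alpha\cdot\nu|)^{-n}.$$

**Origin of the ideas.** We continue the scattered field to complex normal distance, starting at $\Gamma$ itself. This scaling, and the Airy-type lower bound it produces, come from the theory of resonances: Sjöstrand–Zworski [19], Hargé–Lebeau [12] and, for Robin conditions, Jin [14]. Theorem 2 is an elementary variational form of such a bound. In numerical terms the scaling is a conformal perfectly matched layer [16]. Phase extraction in finite elements appears in [10], and Gevrey regularity in diffraction goes back to Lebeau [17].

Our starting point is that scaling and phase extraction together leave a *local* coercive problem whose solution is a non-oscillatory boundary layer. We do not use the Melrose–Taylor parametrix.

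## 2. The envelope equation

### 2.1 Conventions

Constants $C,c>0$ are independent of $k,\alpha,g$ and of the integers $n,N,j,p$ below. We identify $\Gamma$ with the unit sphere by the Gauss map. The following conventions treat the smooth and Gevrey cases together.

* $M_n$ denotes any *admissible* sequence, meaning one that depends only on $\Gamma$. In the Gevrey case we also require $M_n\le C^{n+1}(n+1)^{n/\gamma}$ for some $\gamma(d,\sigma)>0$. Sums, products and fixed affine changes of the index preserve admissibility.
* A family of functions is *regular* if its derivatives of each order $n$ are uniformly bounded. In the Gevrey case the bound must be $C^{n+1}n!^\sigma$. Sums, products, derivatives and compositions of regular families are regular. So are reciprocals of regular families bounded away from zero.
* Given finitely many regular families, there are numbers $R_n\ge n+2$ such that all derivatives of order $l\le n$ are at most $R_n^{l+1}$, and $R_n^n$ is admissible. In the Gevrey case take $R_n=C(n+1)^\sigma$.

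From now on $\nabla$ and $\operatorname{div}$ act on $\Gamma$. Put
$$\psi=\alpha\cdot x|_\Gamma,\qquad a=\nabla\psi,\qquad \mu=\alpha\cdot\nu,\qquad h=k^{-1/3},\qquad \tau=\mu/h.$$
Then $|a|^2=1-\mu^2$ and $\Lambda^2=1+\tau^2$. We assume $h\le1/2$. For $s\ge0$ put
$$r=h^2s,\qquad \hat r=\frac r{1+r},\qquad t=\Lambda s,\qquad z=\omega r,\qquad\omega=e^{i\pi/4}.$$

A *coefficient* is a regular scalar, matrix or tensor function of $(x,\hat r)\in\Gamma\times[0,1]$. For example,
$$(1+r)(I+zS)^{-1}=((1-\hat r)I+\omega\hat rS)^{-1}$$
is a coefficient. Let $\mathcal S$ be the space of smooth functions on $\Gamma\times[0,\infty)$ all of whose derivatives decay rapidly in $s$.

### 2.2 Complex normal distance

**Lemma 1.** *The function $F(x,z)=u^s(x+z\nu(x))$ extends holomorphically from $z>0$ to $|\arg z|<\pi/3$, and $F(x,\omega h^2s)\in\mathcal S$.*

*Proof.* In this proof constants may depend on $k$. Green's formula writes $F$ as an integral over $y\in\Gamma$ of outgoing Hankel kernels in the distance $\varrho$, where
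$$\varrho^2=z^2+2z\,(x-y)\cdot\nu(x)+|x-y|^2 .$$
By convexity $(x-y)\cdot\nu(x)\ge0$. For $|\arg z|\le\pi/3$, all three terms therefore have argument within $\pi/3$ of $\arg z$. Hence $|\varrho^2|\ge|z|^2/2$ and $|\arg\varrho^2|\le2\pi/3$.

The principal square root now gives the extension, and each derivative of $F$ is $O(|z|^{-M})$ near $0$ for some $M$. Since $\varrho=z+O(1)$ at infinity, all derivatives decay exponentially on $\arg z=\pi/4$.

It remains to consider $z\to0$. Let $f(z)$ be a derivative of $F$ at a fixed $x$. Let $f_N$ be its Taylor polynomial of degree $N-1$ at $0$ along the positive axis. On the sector $0<|z|\le1$, $0\le\arg z\le\pi/3$, the function
$$\log|f-f_N|-\big(N-\tfrac3\pi(N+M)\arg z\big)\log|z|$$
is subharmonic, bounded above on the boundary, and at most $C+C\log(1/|z|)$. By the Phragmén–Lindelöf principle it is bounded above.

Thus $f-f_N=O(|z|^{(N-3M)/4})$ on $\arg z=\pi/4$, uniformly in $x$. Taking $N>3M$ shows that every derivative has the same limit on this ray as on the positive axis. ∎

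Put $J=\det(I+zS)$ and $G=(I+zS)^{-2}$. In normal coordinates,
$$\Delta=J^{-1}\partial_zJ\partial_z+J^{-1}\operatorname{div}JG\nabla,$$
and $(\Delta+k^2)F=0$ persists for complex $z$. With $\chi=\exp(\omega b\hat r)$, define
$$w=\chi e^{-ik\psi}F(x,\omega h^2s),\qquad P=-ih^4\chi e^{-ik\psi}(\Delta+k^2)e^{ik\psi}\chi^{-1}.$$
Then $w\in\mathcal S$ and $Pw=0$. With $D=\nabla+ika$, we have
$$P=-\partial_s^2-ih^4D\cdot GD-ih^{-2}+h^2c_1\partial_s+h^4(Gc_2)\cdot D+h^4c_3. \tag{3}$$
The $c_l$ are coefficients, formed from $G$ and the logarithmic derivatives of $J$ and $\chi$.

The terms of size $h^{-2}$ partly cancel. Since $(I-G)/z=S(I+zS)^{-1}+SG$ is a coefficient,
$$ih^{-2}(Ga\cdot a-1)=-i\tau^2+s\cdot(\text{a coefficient}). \tag{4}$$
Consequently
$$P=-\partial_s^2-i\tau^2+A,\qquad A=h^2c_1\partial_s+h^4A_2+hA_1+c_4+sc_5, \tag{5}$$
where $A_l$ is a tangential operator of order $l$ built from coefficients.

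The factor $\chi$ absorbs the Robin term in (1). At $s=0$ the boundary conditions become
$$(I-\Pi)w=-(I-\Pi)g,\qquad \Pi\partial_sw=\bar\omega(\tau-ih^2b)\Pi g.$$
They are also satisfied by the elementary function
$$w_0=-e^{-\bar\omega t}\big[(I-\Pi)g+\Lambda^{-1}(\tau-ih^2b)\Pi g\big].$$
So $\tilde w=w-w_0$ belongs to
$$\mathcal S_0=\{v\in\mathcal S:\ (I-\Pi)v=0\text{ and }\Pi\partial_sv=0\text{ at }s=0\}.$$

## 3. A coercive formulation

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the measure $dV=h^{-1}d\Gamma\,ds$, where $d\Gamma$ is surface measure. Put
$$\|v\|_E^2=\|v\|^2+\|\partial_sv\|^2+\|(1+r)^{-1}h^3\nabla v\|^2.$$
Let $\mathcal H$ be the Hilbert space of functions with $\|v\|_E<\infty$ and $(I-\Pi)v=0$ at $s=0$.

We use the multiplier $q=e^{i\vartheta}$, where $\vartheta=\arg(1+\kappa_0z)$. It is a coefficient. Define $\mathfrak a=\mathfrak a_0+\mathfrak a_1$ by
$$\mathfrak a_0(v,\varphi)=\int q\big(\partial_sv\cdot\partial_s\bar\varphi+ih^4GDv\cdot\overline{D\varphi}-ih^{-2}v\cdot\bar\varphi\big)\,dV,$$
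$$\mathfrak a_1(v,\varphi)=\int\big(h^2(\partial_rq+qc_1)\partial_sv+h^4q(Gc_2)\cdot Dv+h^4qc_3v\big)\cdot\bar\varphi\,dV.$$
Integration by parts gives $\mathfrak a(v,\varphi)=\langle qPv,\varphi\rangle$ for $v\in\mathcal S_0$ and $\varphi\in\mathcal H$.

**Theorem 2.** *There is $k_0(\Gamma)$ such that, for $k\ge k_0$ and $v,\varphi\in\mathcal H$,*
$$|\mathfrak a(v,v)|\ge c\|v\|_E^2,\qquad|\mathfrak a(v,\varphi)|\le Ck^{2/3}\|v\|_E\|\varphi\|_E.$$
*In particular, $\tilde w$ is the unique solution in $\mathcal H$ of*
$$\mathfrak a(\tilde w,\varphi)=\ell(\varphi):=-\langle qPw_0,\varphi\rangle\qquad\text{for all }\varphi\in\mathcal H. \tag{6}$$

*Proof.* We have $h^3D=h^3\nabla+ia$ and $|1+\kappa_jz|\asymp1+r$. This gives the upper bound, and also $|\mathfrak a_1(v,v)|\le Ch\|v\|_E^2$.

At each point use an orthonormal eigenbasis of $S$, and put
$$Q_j=\frac{|h^3D_jv|}{|1+\kappa_jz|},\qquad\theta_j=2\arg(1+\kappa_jz)-\vartheta.$$
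Since $0\le\vartheta\le\arg(1+\kappa_jz)<\pi/4$, we have $0\le\theta_j<\pi/2$. Direct computation gives
$$\operatorname{Re}\mathfrak a_0(v,v)=\int\Big(\cos\vartheta\,|\partial_sv|^2+h^{-2}\sin\vartheta\,|v|^2+h^{-2}\sum_j\sin\theta_j\,Q_j^2\Big)dV,$$
$$h^2\operatorname{Im}\mathfrak a_0(v,v)=\int\Big(h^2\sin\vartheta\,|\partial_sv|^2-\cos\vartheta\,|v|^2+\sum_j\cos\theta_j\,Q_j^2\Big)dV.$$

Now $\sin\vartheta\ge c\hat r$, so $h^{-2}\sin\vartheta\ge c$ for $s\ge1$. Also
$$\int_0^1|v|^2ds\le C\int_0^2|\partial_sv|^2ds+C\int_1^2|v|^2ds.$$
Hence $\|v\|^2+\|\partial_sv\|^2\le C\operatorname{Re}\mathfrak a_0(v,v)$. Since $\sin\theta_j+\cos\theta_j\ge1$, we also have
$$\sum_j\|Q_j\|^2\le h^2\operatorname{Re}\mathfrak a_0(v,v)+h^2\operatorname{Im}\mathfrak a_0(v,v)+\|v\|^2.$$
Therefore $\|v\|_E^2\le C|\mathfrak a_0(v,v)|$. For small $h$ the term $\mathfrak a_1$ is absorbed. ∎

From now on $k\ge k_0$. Define the dual norm
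$$\|f\|_*=\sup_{0\ne\varphi\in\mathcal H}\frac{|\langle qf,\varphi\rangle|}{\|\varphi\|_E}\le\|f\|.$$
There is $\delta_0>0$ such that the following holds. If $F$ is a smooth positive weight of polynomial growth with $|\partial_s\log F|+h|\nabla\log F|\le\delta_0$, then
$$\|Fv\|_E\le C\|FPv\|_*\qquad(v\in\mathcal S_0). \tag{7}$$

To see this, put $\varphi=Fv$, so that $\langle qFPv,\varphi\rangle=\mathfrak a(F^{-1}\varphi,F\varphi)$. This differs from $\mathfrak a(\varphi,\varphi)$ only by terms in which a derivative falls on $F$. Since $h^4|\nabla\log F||D\varphi|\le\delta_0|h^3D\varphi|$, these terms are at most $C\delta_0\|\varphi\|_E^2$. Theorem 2 then gives (7).

## 4. Uniform estimates in Schwartz norms

Choose orthonormal coordinates in which $\alpha$ is the last basis vector. For each elementary antisymmetric matrix $E$, let $\Omega_E$ be differentiation along the rotation field $\nu\mapsto E\nu$ of the sphere. In the Maxwell case, let $\Omega_E$ be this derivative minus the matrix $E$.

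In all cases the $\Omega_E$ commute with $\Pi$, so they preserve $\mathcal S_0$. Their commutators are constant linear combinations of the $\Omega_E$, and their principal parts span $T\Gamma$.

We form words $W$ from three kinds of *letters*:

* $Z=h\Omega_E$, for any $E$, with degree 1;
* $Y=\Omega_E$, for those $E$ with $E\alpha=0$, with degree 2;
* $\partial_s$, with degree 2.

The degree of a word is the sum of the degrees of its letters. Each $Y$ commutes with $\tau$. Every iterated commutator of letters with $\tau$ is a function bounded by 1. By (5), with new coefficients,
$$A=h^2c_1\partial_s+h^2\sum c_{ZZ'}ZZ'+\sum c_ZZ+c_4+sc_5. \tag{8}$$
Let $\|v\|_{(n)}$ be the maximum of $\|(1+|\tau|+s)^nWv\|$ over words of length at most $n$.

**Proposition 1.** *For $v\in\mathcal S_0$, $\ \|v\|_{(n)}\le M_n\|Pv\|_{(12n)}$.*

*Proof.* Put $N=3n$, $R=R_{N+1}$ and $B=C_0R^4$, where $C_0$ is a large constant. For $\deg W\le N$ define
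$$\rho=(B^2+\tau^2+s^2)^{1/2}\ge B,\qquad F_W=\rho^{4(N-\deg W)}.$$
The logarithmic derivatives required in (7) are $O(N/B)$, so (7) applies to each $F_W$.

*Step 1: tangential words.* Let $\mathcal N$ be the maximum of $\|F_WWv\|_E$ over words in $Z,Y$ of degree at most $N$. It is finite because $v\in\mathcal S$. Fix such a word $W$ and write $F=F_W$. Leibniz's rule gives
$$PWv=WPv-\sum_{I\ne\emptyset}P_IW'v.$$
Here $I$ is a set of positions in $W$, $P_I$ is the iterated commutator of those letters with $P$, and $W'$ is the remaining word.

Suppose $I$ has $l$ letters of total degree $m$, of which $l'$ are of type $Z$. Then $P_I$ is the sum of

* a function bounded by $C^l\rho^2$, coming from $\tau^2$; and
* $h^{l'}$ times an operator of the form (8), whose coefficients and their first derivatives are at most $(CR)^{l+2}$.

In the terms $h^2ZZ'$, move $h^2Z$ onto the test function $\varphi$ in the dual norm. This costs a factor $1+r$, because $\|(1+r)^{-1}h^2Z\varphi\|\le C\|\varphi\|_E$. We obtain
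$$\|FP_IW'v\|_*\le(CR)^{l+2}\Big(\|F\rho^2W'v\|+\|F\partial_sW'v\|+h^{l'}\sum_Z\|F(1+r)ZW'v\|\Big). \tag{9}$$

We claim that the bracket is at most $CB^{-m}\mathcal N$. Since $F_{W'}=\rho^{4m}F$, its first two terms are at most $CB^{2-4m}\mathcal N$. For the last term there are two cases.

If $m\ge2$, we use $F_{ZW'}=\rho^{4(m-1)}F$ and $1+r\le2\rho$. They give the bound $CB^{5-4m}\mathcal N\le CB^{-m}\mathcal N$.

If $m=1$, then $l'=1$ and $F_{ZW'}=F$. Since $h\le B^{-1}+Bh^2$, we have
$$h(1+r)\le B^{-1}+2h^2\rho.$$
The part with $B^{-1}$ contributes at most $CB^{-1}\mathcal N$. The other part is controlled by the energy norm of the shorter word:
$$\|F\rho\,h^2ZW'v\|\le2B^{-2}\|F_{W'}(1+r)^{-1}h^2ZW'v\|\le CB^{-2}\mathcal N.$$
This proves the claim.

There are at most $R^l$ sets $I$ of size $l$, and $m\ge l$. So (7) and (9) give
$$\mathcal N\le C\mathcal R+C\sum_{l\ge1}(CR^4/B)^l\,\mathcal N,\qquad\mathcal R:=\max_{\deg W\le N}\|\rho^{4N}WPv\|,$$
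where the maximum defining $\mathcal R$ is over words in all the letters. For large $C_0$ we conclude that $\mathcal N\le C\mathcal R$.

*Step 2: normal derivatives.* Let $\mathcal N'$ be the maximum of $\|F_WWv\|$ over all words of degree at most $N$. The letter $\partial_s$ commutes with the others. Words containing it at most once contribute at most $C\mathcal N$. Any other word is $W=W_1\partial_s^2$, and
$$Wv=-W_1Pv+W_1(A-i\tau^2)v.$$
All words occurring in (8) have degree at most 2. Expand the last term by Leibniz's rule. A term in which $l\ge0$ letters fall on the multiplying function is a word of degree at most $\deg W-2-l$ applied to $v$, times a function bounded by $(CR)^{l+1}\rho^2$. Hence
$$\mathcal N'\le C\mathcal R+\sum_{l\ge0}R^l(CR)^{l+1}B^{2-4(2+l)}\,\mathcal N'.$$
For large $C_0$ this gives $\mathcal N'\le C\mathcal R$.

A word of length at most $n$ has degree at most $2n$, so its weight is at least $\rho^{4n}$. Therefore
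$$\|v\|_{(n)}\le C^n\mathcal N'\le C^{n+1}B^{12n}\|Pv\|_{(12n)}.$$
This constant is admissible. ∎

## 5. Regularity of the envelope

### 5.1 Dyadic zones

Let $L$ be the largest integer with $2^Lh\le1$. Divide $\Gamma$ into *zones* $K$, each with a *level* $j$:

* level 0 is the band $|\tau|\le1$;
* level $j$, for $1\le j<L$, consists of the two bands $2^{j-1}\le\pm\tau\le2^j$;
* level $L$ consists of the two caps $\pm\tau\ge2^{L-1}$.

The caps begin at $|\mu|=\mu_*:=2^{L-1}h\in(\frac14,\frac12]$. Write $\nu=(\nu',\mu)$, and project the sphere radially onto the boundary of a cylinder:
$$\mathbf n=\nu\big/\max\big(|\nu'|,\ |\mu|\sqrt{1-\mu_*^2}/\mu_*\big).$$

On a band, $\mathbf n=(y,\zeta)$ with $y\in\mathbb S^{d-2}$. We use the coordinates $\xi=(\xi_1,y)$, where $\xi_1$ is an affine function of $\zeta$ ranging over $[0,1]$. On a cap, $\mathbf n=(\xi,\text{const})$, and $\xi$ ranges over the closed unit ball of $\mathbb R^{d-1}$.

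On each zone we use the variables $(\xi,t)$. The symbol $\partial^\beta$ denotes a product of $|\beta|$ derivatives in these variables, with rotation fields serving as derivatives on $\mathbb S^{d-2}$. Put
$$[v]_{n,K}=\max_{|\beta|\le n}\ \sup_{K\times[0,\infty)}(1+t)^n|\partial^\beta v|.$$

**Theorem 3.** *On every zone of level $j$, $\ [w-w_0]_{n,K}\le M_n4^{-j}$.*

We first record four facts about these coordinates, each uniform over the zones.

**(i)** The functions $2^{-j}\tau$, $(2^{-j}\Lambda)^{\pm1}$ and $(dV/d\xi\,dt)^{\pm1}$ are regular. This holds because the zone has width $\asymp2^jh\le1$ and $ds=dt/\Lambda$.

Every coefficient is also a regular function of $(\xi,t)$. Indeed, $\hat r=1-\lambda/(\lambda+\epsilon t)$ with $\lambda=2^{-j}\Lambda\asymp1$ and $\epsilon=2^{-j}h^2\le1$. This expression is holomorphic and bounded in a fixed complex neighbourhood of the range of $(\lambda,t)$.

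**(ii)** At fixed $s$, the families $\{I,2^jZ,Y\}$ and $\{I,\partial_\xi\}$ are linear combinations of one another with regular coefficients. Moreover,
$$\partial_s=\Lambda\partial_t,\qquad\partial_\xi|_s=\partial_\xi|_t+(\partial_\xi\log\Lambda)\,t\partial_t.$$

**(iii)** By (8), (i) and (ii), $A=(1+t)^2\sum_{|\beta|\le2}c_\beta\partial^\beta$ with regular $c_\beta$.

**(iv)** The two families of norms are related by
$$\|v\|_{(n)}\le M_n\sum_K4^{nj}[v]_{2n+1,K},\qquad4^j[v]_{n,K}\le M_n\|v\|_{(5n+3d+2)}. \tag{10}$$

To prove (10), note from (ii) that each letter is $2^j(1+t)$ times a regular combination of $I$ and the $(\xi,t)$-derivatives, and conversely. A product of $n$ such operators expands into at most $(Cn)^n$ terms, each with coefficient at most $(CR_n^22^j(1+t))^n$. Now use
$$dV\asymp d\xi\,dt,\qquad 1+|\tau|+s\le C2^j(1+t),\qquad 2^j\le C(1+|\tau|),\qquad 1+t\le(1+|\tau|+s)^2.$$
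The first inequality in (10) follows directly. The second follows after Sobolev embedding in $(\xi,t)$ with $d$ extra derivatives.

### 5.2 Proof of Theorem 3

Put $P_0=-\partial_t^2-i$. By (5), $P=\Lambda^2P_0+(A+i)$. The inverse of $P_0$ with the homogeneous boundary conditions is
$$\mathcal Gf(t)=\frac1{2\bar\omega}\int_0^\infty\Big(e^{-\bar\omega|t-t'|}+(2\Pi-I)e^{-\bar\omega(t+t')}\Big)f(t')\,dt'.$$
Starting from $w_0$, define
$$w_{l+1}=-\Lambda^{-2}\mathcal G(A+i)w_l\in\mathcal S_0.$$
Since $P_0w_0=0$, the sum telescopes:
$$P(w_0+\dots+w_N)=(A+i)w_N. \tag{11}$$
We claim that, for all $n,N$ and $0\le l\le N$,
$$[w_l]_{n,K}+[(A+i)w_l]_{n,K}\le M_{n+N}\,4^{-lj}. \tag{12}$$

Put $n_*=n+2N+2$ and $R=R_{n_*}$. For $0\le l\le N+1$ let
$$|f|_l=\max_{|\beta|\le n_*-2l}R^{-2|\beta|}\sup_{K\times[0,\infty)}e^{\eta_lt}|\partial^\beta f|,\qquad\eta_l=\frac12-\frac l{4N+4}.$$
In these norms, multiplication by one of our regular functions costs at most $R(1+1/R)^{n_*}\le3R$. In passing from $l$ to $l+1$, two derivatives cost $R^4$. The factor $(1+t)^2$ costs $CR^2$, because $\eta_l$ decreases. Thus (iii) gives
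$$|(A+i)f|_{l+1}\le CR^7|f|_l.$$

Since $\operatorname{Re}\bar\omega>1/2$, the two scalar integral operators in $\mathcal G$ and their first $t$-derivatives are uniformly bounded for the weights $e^{\eta_lt}$. They commute with $\partial_\xi$. Higher $t$-derivatives follow from the differential equations they satisfy. Allowing for multiplication by $\Pi$ and $\Lambda^{-2}$, we get
$$|\Lambda^{-2}\mathcal Gf|_l\le CR^24^{-j}|f|_l.$$
Finally $|w_0|_0\le CR$. So $|w_l|_l\le(CR^9)^{l+1}4^{-lj}$. Since $(1+t)^n\le M_ne^{t/4}$, (12) follows.

Now fix $n$. Put $n'=5n+3d+2$, $N=12n'+1$ and $v=w-\sum_{l=0}^Nw_l\in\mathcal S_0$. Combining Proposition 1 with (10)–(12) gives
$$4^j[v]_{n,K}\le M_n\|v\|_{(n')}\le M_n\|(A+i)w_N\|_{(12n')}\le M_n\sum_{j'\ge0}4^{(12n'-N)j'}\le M_n.$$
By (12), the sum $w_1+\dots+w_N$ obeys the same bound. ∎

## 6. The method and the proof of Theorem 1

### 6.1 The method

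Put $T=\sqrt p$. Call a zone *active* if its level is at most $p$. There are at most $2p+1$ active zones, whatever the value of $k$.

An *element* is the set $x\in K$, $0\le t\le T$, for an active zone $K$. In the variables $(\xi,t)$ it is a product of intervals with a sphere or a ball. A polynomial has *degree at most $p$* if this holds in each factor.

Let $V_p\subset\mathcal H$ consist of the continuous functions that

* are polynomials of degree at most $p$ on each element;
* vanish outside the elements;
* satisfy $(I-\Pi)v=0$ at $t=0$.

In the Maxwell case the last condition is the polynomial identity $\mathbf n\times v=0$.

Expand $D$ in $\mathfrak a$, and carry out the cancellation (4) analytically. By (i)–(iii),
$$\mathfrak a(v,\varphi)=\sum_K4^j\!\!\sum_{|\beta|,|\beta'|\le1}\int(1+t)^2c_{\beta\beta'}\,\partial^\beta v\cdot\overline{\partial^{\beta'}\varphi}\,d\xi\,dt,\qquad\ell(\varphi)=\sum_K\int c_0\cdot\bar\varphi\,d\xi\,dt. \tag{13}$$
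Here $c_{\beta\beta'}$ and $c_0$ are explicit regular functions. In particular, they do not oscillate with $k$.

On each element take a quadrature rule with positive weights and $O(p^d)$ nodes that is exact for degree $3p$. Product Gauss rules in polar coordinates have these properties. Let $\mathfrak a_p,\ell_p$ be the resulting approximations of (13).

**The method.** Find $v_p\in V_p$ such that
$$\mathfrak a_p(v_p,\varphi)=\ell_p(\varphi)\qquad\text{for all }\varphi\in V_p. \tag{14}$$
Then, at $s=0$, set
$$u_p=e^{ik\psi}(g+w_0+v_p),\qquad u'_p=e^{ik\psi}\big(ik\mu g+(\bar\omega h^{-2}\partial_s-b)(w_0+v_p)\big). \tag{15}$$
With $\tilde w$ in place of $v_p$, these formulas give $u$ and $\partial_\nu u$ exactly.

### 6.2 Polynomial approximation

From now on $\varepsilon_p$ denotes any sequence of the size stated in Theorem 1. Multiplication by $p^C$ preserves this class. The class contains $\inf_nM_np^{-n/2}$; in the Gevrey case choose $n$ to be a small power of $p$.

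We use the classical Markov–Nikolskii inequality on an element:
$$\|\varphi\|_{C^1}\le Cp^C\|\varphi\|_{L^2}\qquad\text{for polynomials of degree at most }p. \tag{16}$$
Norms on elements always refer to the variables $(\xi,t)$.

**Lemma 2.** *If $|\partial^\beta f|\le M_{|\beta|}$ on an element for all $\beta$, then $f$ is within $\varepsilon_p$ in $C^1$ of a polynomial of degree at most $p-1$.*

*Proof.* Rescale the intervals to $[-1,1]$. Derivatives of order $2n$ are then at most $M_np^n$.

Let $\mathcal L$ be the sum of the operators $-\Delta$ on the sphere factor and $-\operatorname{div}((I-xx^T)\nabla)$ on each ball or interval factor. It is symmetric on smooth functions. Its eigenfunctions are products of orthogonal polynomials, and those of degree greater than $l$ have eigenvalue at least $l^2$. So the orthogonal projection $\pi_l$ onto degree at most $l$ satisfies
$$\|f-\pi_lf\|_{L^2}\le l^{-2n}\|\mathcal L^nf\|_{L^2}\le M_n(p/l^2)^n.$$
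Apply the Markov–Nikolskii inequality to $\pi_{l+1}f-\pi_lf$, and sum over $l\ge p-1$. This gives $\|f-\pi_{p-1}f\|_{C^1}\le M_np^{C-n}$ for all $n\ge C$. Optimise over $n$. ∎

Define
$$\|v\|_\sharp=\max_{K\text{ active}}2^j\|v\|_{C^1(K\times[0,T])}.$$

**Lemma 3.** *There is $f_p\in V_p$ with $\|\tilde w-f_p\|_\sharp\le\varepsilon_p$.*

*Proof.* First let $f$ be a continuous scalar function with $[f]_{n,K}\le M_n4^{-j}$ for all $n,K$. Lemma 2 gives polynomials $f_K$ of degree at most $p-1$ with $C^1$ error $\varepsilon_p4^{-j}$.

Subtract $(t/T)f_K(\xi,T)$ from $f_K$. If $f$ vanishes at $t=0$, also subtract $(1-t/T)f_K(\xi,0)$. Both corrections have $C^1$ norm at most $\varepsilon_p4^{-j}$. For the first, this is because $f$ and its first derivatives are at most $M_nT^{-n}4^{-j}$ at $t=T$.

Set $f_K=0$ on inactive zones. The jump across each interface is a polynomial in $(y,t)$ that satisfies the same end conditions in $t$. Its $C^1$ norm is at most $\varepsilon_p4^{-j}$ between active zones, and at most $C4^{-p}$ between levels $p$ and $p+1$.

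Each of these interfaces borders an active band. Remove the jump on that band, using the affine function of $\xi_1$ that equals 1 at the interface and 0 at the other edge. The result is continuous and within $\varepsilon_p$ of $f$ in $\|\cdot\|_\sharp$.

By Theorem 3, this proves the acoustic cases. In the Maxwell case write
$$\tilde w=(I-\Pi)\tilde w+\mathbf n\,\frac{\mathbf n\cdot\tilde w}{|\mathbf n|^2}.$$
Apply the construction to the components of $(I-\Pi)\tilde w$, which vanish at $t=0$, and to $\mathbf n\cdot\tilde w/|\mathbf n|^2$. Since $\mathbf n$ is continuous, normal to $\Gamma$, and of degree one on each zone, the resulting function lies in $V_p$. ∎

### 6.3 Proof of Theorem 1

*Stability.* A function $\varphi\in V_p$ vanishes at $t=T$. By (16), Poincaré's inequality and $\partial_s=\Lambda\partial_t$, on each element
$$2^j\|\varphi\|_{C^1}\le Cp^C2^j\|\partial_t\varphi\|_{L^2}\le Cp^C\|\varphi\|_E.$$
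So Theorem 2 and (13) give, for $\varphi\in V_p$ and piecewise smooth $v\in\mathcal H$,
$$|\mathfrak a(\varphi,\varphi)|\ge cp^{-C}\|\varphi\|_\sharp^2,\qquad|\mathfrak a(v,\varphi)|\le Cp^C\|v\|_\sharp\|\varphi\|_\sharp. \tag{17}$$
The factor $k^{2/3}$ in Theorem 2 has now been replaced by a power of $p$.

*Quadrature.* By Lemma 2, the functions $(1+t)^2c_{\beta\beta'}$ and $c_0$ are within $\varepsilon_p$ of polynomials of degree at most $p$ on each element. With those polynomials in their place, the quadrature in (13) is exact on $V_p$. The weights are positive and sum to $O(T)$ on each element. Hence, for $v,\varphi\in V_p$,
$$|(\mathfrak a-\mathfrak a_p)(v,\varphi)|\le\varepsilon_p\|v\|_\sharp\|\varphi\|_\sharp,\qquad|(\ell-\ell_p)(\varphi)|\le\varepsilon_p\|\varphi\|_\sharp. \tag{18}$$
It follows that $\mathfrak a_p$ satisfies (17) on $V_p$ for $p\ge p_0$, with $p_0$ independent of $k$. Thus (14) is uniquely solvable.

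*Error.* Put $\varphi=v_p-f_p$. By (6) and (14),
$$\mathfrak a_p(\varphi,\varphi)=(\ell_p-\ell)(\varphi)+\mathfrak a(\tilde w-f_p,\varphi)+(\mathfrak a-\mathfrak a_p)(f_p,\varphi).$$
Theorem 3 and Lemma 3 give $\|f_p\|_\sharp\le C$. By (17), (18) and Lemma 3, the right side is therefore at most $\varepsilon_p\|\varphi\|_\sharp$ in modulus. Hence $\|\tilde w-v_p\|_\sharp\le\varepsilon_p$.

On an inactive zone $v_p=0$, and Theorem 3 bounds $\tilde w$ in $C^1$ by $C4^{-j}\le C2^{-p}2^{-j}$. So on every zone, at $t=0$,
$$|\partial^\beta(\tilde w-v_p)|\le\varepsilon_p\Lambda^{-1}\qquad(|\beta|\le1).$$
Insert this in (15), using $\partial_s=\Lambda\partial_t$ and $|\nabla f|\le Ch^{-1}|\partial_\xi f|$ at $t=0$. This gives (2).

*Cost.* There are $O(p)$ elements, each with $O(p^d)$ polynomials and $O(p^d)$ nodes. At each node, the functions in (13) take $O(1)$ operations to evaluate, since they involve at most two derivatives of $S$. The conditions defining $V_p$ are $O(p^{d+1})$ linear equations. Finding a basis, assembling (14) and solving it by Gaussian elimination therefore take $O(p^{3d+3})$ operations. ∎

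## 7. Remarks

**Conditioning.** On $V_p$, the Hilbert norm $(\sum_K4^j\|v\|_{L^2(K\times[0,T])}^2)^{1/2}$ is equivalent to $\|\cdot\|_\sharp$ up to powers of $p$. By (17) and (18), the matrix of (14) in any basis orthonormal for this norm has condition number at most $Cp^C$, uniformly in $k$.

**Scope.** I have not optimised $\gamma$ or the powers of $p$, and I report no numerical experiments. The operation count concerns the boundary data and does not include later evaluation of exterior potentials. Formulation (6) is not a boundary integral equation. It removes the need for the coercivity hypothesis of [1], but does not decide whether the classical Neumann integral operators are coercive.
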